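\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}

\title[Eventual Gevrey smoothing for the Kac equation]{Eventual Gevrey smoothing for the spatially inhomogeneous non-cutoff Kac equation with arbitrary data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spatially periodic Kac equation without angular cutoff, with a singularity of any order $0<s<1$. For every initial datum of finite mass, energy and entropy, we construct a global weak solution which, after a finite time, is of Gevrey class $1+\frac1{2s}$ in position and velocity and converges to a Maxwellian. We assume no smallness, no regularity and no a priori bound on the macroscopic densities.
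\end{abstract}

\maketitle

\section{Introduction}

When particles interact at long range, the Boltzmann collision operator acts as a fractional diffusion in velocity, and solutions are expected to become smooth. Desvillettes \cite{D} first proved this for the spatially homogeneous Kac model. For the spatially inhomogeneous Kac equation, Lerner, Morimoto, Pravda-Starov \& Xu \cite{LMPX} showed that a fluctuation of the Maxwellian which is small in $H^1_xL^2_v$ instantly becomes Gevrey of order $1+\frac1{2s}$. The class of data and the index were improved in \cite{CLXX,CCX}, and the corresponding theory for the Boltzmann equation near equilibrium was developed in \cite{DLL,CLX}. Perturbations which are small in weighted $L^\infty$ spaces are treated in \cite{AMSY,SS}. Far from equilibrium, Imbert \& Silvestre \cite{IS} proved $C^\infty$ estimates under the assumption that the mass, energy and entropy densities obey pointwise bounds. The convergence theorem of Desvillettes \& Villani \cite{DV} is conditional as well.

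All these results concern solutions which are already known to be under control. For data with only finite mass, energy and entropy, the available objects are the renormalized solutions of \cite{DL,AV}, and they are not known to become bounded. More can be said in one space dimension under angular cutoff, thanks to the interaction functional of Bony \cite{Bo} and Cercignani \cite{C1}. It yields weak solutions \cite{C2}, strong solutions for truncated kernels \cite{BCP,W}, and the recent global well-posedness theorem of Zhu \cite{Z} for hard spheres. The results on strong solutions require a collision rate which vanishes at small relative speed. As explained in \cite{Z}, rates $|v-v_*|^\gamma$ with $\gamma<1$ meet a scaling obstruction. Kac's model corresponds to $\gamma=0$.

In this article we show that the smoothing effect of \cite{LMPX} nevertheless takes place for arbitrary data, after a waiting time. The equation is
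\begin{equation}\label{kac}
\partial_tf+v\partial_xf=K(f,f),\qquad f|_{t=0}=f_0,\qquad (x,v)\in\T\times\R,
\end{equation}
where $\T=\R/\mathbb Z$ and
$$K(g,f)=\int_{|\theta|\le\frac\pi4}\beta(\theta)\int_\R(g'_*f'-g_*f)\,dv_*\,d\theta,\qquad v'+iv'_*=e^{i\theta}(v+iv_*).$$
Integrals in $\theta$ are principal values. The cross section is even, continuous and positive for $0<|\theta|\le\frac\pi4$, and
\begin{equation}\label{beta}
\beta(\theta)=b_0|\theta|^{-1-2s}\big(1+O(\theta^2)\big),\qquad b_0>0,\quad 0<s<1.
\end{equation}
This includes the cross section of \cite{LMPX}. The equilibria of unit mass are
$$\mu_\vartheta(v)=(2\pi\vartheta)^{-1/2}e^{-v^2/(2\vartheta)},\qquad\vartheta>0.$$
The equation is invariant under $f\mapsto\lambda\sigma f(\lambda t,\lambda\sigma x,\sigma v)$, so there is no loss in normalizing both the period and the mass. Our only assumption is
\begin{equation}\label{data}
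f_0\ge0,\qquad\iint f_0\,dxdv=1,\qquad\iint f_0\,(v^2+|\log f_0|)\,dxdv\le H_0<\infty.
\end{equation}
A \emph{weak solution} is a function $f\ge0$ of bounded mass and energy, weakly continuous in time with values in $L^1$, with the following property. For every $\chi\in C_c^\infty(\R)$, the quantity $\int K(f,f)\chi\,dv$ given by \eqref{weak} below is locally integrable in $(t,x)$, and
$$\partial_t\int f\chi\,dv+\partial_x\int vf\chi\,dv=\int K(f,f)\chi\,dv$$
in the sense of distributions. This involves neither renormalization nor a defect measure. Our main result is as follows.

\begin{theorem}\label{main}
Assume \eqref{beta} and \eqref{data}. Then \eqref{kac} has a global weak solution $f$, of constant mass, whose energy and entropy never exceed those of $f_0$, and which has the following properties.

\emph{(i)} There are a constant $C$, depending only on $\beta$ and $H_0$, and a bounded set $\Sigma\subset[0,\infty)$ of measure at most $C$, such that for all $t\notin\Sigma$,
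\begin{equation}\label{gev}
\forall j,l\ge0,\qquad\|\partial_x^j\partial_v^lf(t)\|_{L^\infty(\T\times\R)}\le C^{j+l+1}(j!\,l!)^{1+\frac1{2s}}.
\end{equation}
In particular, $f$ is a classical solution after a finite time $T_*$.

\emph{(ii)} There is $\vartheta>0$ such that, for every $k<3$,
$$\lim_{t\to\infty}\big\|\jp v^k\big(f(t)-\mu_\vartheta\big)\big\|_{L^\infty(\T\times\R)}=0.$$
\end{theorem}

Near equilibrium the waiting time is short, and the Sobolev smallness of \cite{LMPX} can be replaced by smallness of the relative entropy. Such data may be unbounded and may contain vacuum.

\begin{theorem}\label{small}
For every $t_1>0$ there is $\eps>0$ such that, if $f_0\ge0$ has unit mass and $\iint f_0\log(f_0/\mu_1)\,dxdv\le\eps$, then the solution of Theorem~\ref{main} satisfies \eqref{gev} for all $t\ge t_1$, with $C=C(\beta,t_1)$.
\end{theorem}

Theorem~\ref{main} is the analogue of Leray's eventual regularity theorem for the Navier--Stokes equations \cite{Le}. As in that case, the problem is supercritical. By the scaling above, a fully nonlinear structure made of particles of speed $w\ll1$ carries a mass of order $w$ only, so the conservation laws do not see it. We do not prove that $f$ is smooth or unique before $T_*$. Nor do we prove that the energy is conserved, so that we only know $\vartheta\le\iint v^2f_0$. The Gevrey index is that of \cite{LMPX} and is not claimed to be optimal.

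The main step passes from closeness to a Maxwellian $\mu$ in $L^1$ to closeness in $L^\infty$. At that stage the diffusion coefficient is bounded neither above nor below, so the kinetic De Giorgi theory of \cite{GIMV,AMSY} does not apply. We run instead a De Giorgi iteration in $L^1$ on the excess $p=(|f-\mu|-\lambda\jp v^{-k})_+$. It rests on three observations.

First, the supercritical collisions, those between two slow particles of $p$, disappear exactly if every test function is a collision invariant near $v=0$. A related use of truncated conservation laws appears for reaction--diffusion systems in \cite{CGV}.

Second, where the velocity support of $p$ is thin, the singularity of $\beta$ destroys $p$ quickly. Where it is thick, the excess particles cross each other, and the interaction functional shows that such events are superlinearly rare. This dichotomy replaces the hypoelliptic gain of integrability. The idea of applying the interaction functional to a truncation of $f$ is due to Zhu \cite{Z}.

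Third, particles with equal velocities collide without crossing. These collisions are controlled by a weight which is concave in $v^2$.

Section~\ref{s2} collects estimates on the collision operator, and Section~\ref{s3} proves a hypoelliptic estimate which loses no velocity weight. Weak solutions are constructed in Section~\ref{s4}. The De Giorgi iteration is carried out in Section~\ref{s5}. Section~\ref{s6} establishes the Gevrey regularity and concludes. Three standard tools are recalled in the appendix (Section~\ref{s7}).

\section{Estimates on the Kac collision operator}\label{s2}

We fix $k$ with $\max(\frac52,2+s)<k<3$ and set $a=2k-4$, $\iota=3-k$. Then
$$\max(1,2s)<a<2,\qquad k=a+1+\iota,\qquad a+2\iota=2.$$
Let $z$ be a smooth, increasing, concave function with $z(r)=1+r$ on $[0,25]$ and $z'(r)=r^{a/2-1}$ for $r\ge26$. We use the notation
$$m(v)=\jp v^{-k},\qquad\omega(v)=z(v^2)\approx\jp v^a,\qquad R=\sqrt{v^2+v_*^2},\qquad\varpi=R^2\jp R^{a-2},$$
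together with $\rho=\int f\,dv$ and $Y=\partial_t+v\partial_x$. Note that $m\omega$ is integrable.

For $3\le N\le\infty$, an index $N$ refers to the cross section $\beta_N=\beta\one_{|\theta|\ge1/N}$; it is omitted when $N=\infty$. The letter $\mu$ denotes an element of $\mathscr M=\{\mu_\vartheta:\vartheta_-\le\vartheta\le\vartheta_+\}$, where $\vartheta_\pm>0$ are chosen so that $\mathscr M$ contains every $\mu_\vartheta$ of energy and entropy at most $H_0$. Constants may depend on $\beta$, $k$ and $H_0$, but not on $N$ or $\mu$.

\subsection{Weights and barriers}
Set
$$L_N\chi(v,v_*)=\int\beta_N\big(\chi(v')-\chi(v)\big)d\theta,\qquad\Delta_N\chi=L_N\chi(v,v_*)+L_N\chi(v_*,v).$$
The weak and strong forms of the collision operator are
\begin{equation}\label{weak}
\int K_N(g,f)\chi\,dv=\iint g_*f\,L_N\chi\,dvdv_*,\qquad K_N(g,f)=\int g(v_*)\,K_{N,v_*}f\,dv_*,
\end{equation}
where
$$K_{N,v_*}f(v)=\int\beta_N\Big[\frac1{\cos\theta}f\Big(\frac{v+v_*\sin\theta}{\cos\theta}\Big)-f(v)\Big]d\theta.$$
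If $\chi$ is a linear combination of $1$ and $v^2$ on $[-w,w]$, then $\Delta_N\chi=0$ for $R\le w$.

\begin{lemma}\label{weights}
\emph{(i)} If $|\chi^{(j)}|\le A\jp v^{a-j}$ for $j\le2$, then $|L_N\chi|\le CA\jp R^a$. The same holds with any exponent in $(\max(1,2s),2)$ in place of $a$.

\emph{(ii)} There is $R_1\ge5$ such that
$$\Delta_N\omega\le-cR^a\one_{R\ge R_1}+C|v-v_*|^2R^{a-2}\one_{R\ge5}.$$
\end{lemma}

\begin{proof}
(i) The derivative $\partial_v\chi$ is globally H\"older continuous of order $a-1$. Hence
$$\chi(v')-\chi(v)=\partial_v\chi(v)(v'-v)+O(A|\theta R|^a).$$
The remainder is integrable against $\beta$ because $a>2s$. The linear term contributes $v\partial_v\chi(v)\int\beta_N(\cos\theta-1)d\theta$.

(ii) We may assume $R\ge5$. Write $(v,v_*)=R(\cos\alpha,\sin\alpha)$ and $Z(\alpha)=\omega(v)+\omega(v_*)$. Then
$$\Delta_N\omega=h(\alpha):=\int\beta_N\big(Z(\alpha+\theta)-Z(\alpha)\big)d\theta.$$
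By concavity of $z$, the function $Z$ is maximal at $\frac\pi4$, so $h(\frac\pi4)\le0$. As $R\to\infty$, $R^{-a}Z$ tends uniformly to a positive multiple of $|\cos\alpha|^a+|\sin\alpha|^a$. Keeping only the angles $\frac\pi8\le\theta\le\frac\pi4$, we get $h(\frac\pi4)\le-cR^a$ for large $R$.

Next, $\|Z''\|_{L^1}\le CR^a$ because $a>1$, and $|Z^{(4)}|\le CR^a$ for $|\alpha-\frac\pi4|\le\frac\pi8$. Thus $|h''|\le CR^a$ for $|\alpha-\frac\pi4|\le\frac\pi{16}$. The function $h$ is $\pi$-periodic and even about $\frac\pi4$, and $|h|\le CR^a$ by (i). Therefore $h(\alpha)\le h(\frac\pi4)+CR^a\sin^2(\alpha-\frac\pi4)$. Finally, $|v-v_*|^2=2R^2\sin^2(\alpha-\frac\pi4)$.
\end{proof}

\begin{lemma}\label{barrier}
Let $h$ be $m$ or $\mu$. Then
\begin{equation}\label{bar1}
|K_{N,v_*}h(v)|\le Cm(v)+C|v_*|^{2s}\jp v^{-1-2s}\one_{\jp v\le4|v_*|}.
\end{equation}
Consequently, $|K_N(f,h)|\le C\jp v^{-1-2s}\int|f|\omega\,dv$. Moreover, if $0\le f\le Cm+p$ with $p\ge0$, then for every measurable set $E$,
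\begin{equation}\label{bar2}
\int_E|K_N(f,h)|\,\omega\,dv\le C\int_Em\omega\,dv+C\int p\,\omega\,dv.
\end{equation}
\end{lemma}

\begin{proof}
Where $|v_*\theta|\le\jp v/4$, the bracket defining $K_{N,v_*}h$ has a second derivative in $\theta$ bounded by $Cm(v)(1+v_*^2\jp v^{-2})$. These angles contribute at most $Cm(v)(1+|v_*|^{2s}\jp v^{-2s})$.

Other angles exist only if $\jp v\le4|v_*|$. Their loss term obeys the same bound. For their gain term we use $\beta\le C(|v_*|/\jp v)^{1+2s}$ and $\int m(v+v_*\sin\theta)d\theta\le C/|v_*|$. This proves \eqref{bar1}.

The right side of \eqref{bar1} has integral at most $Cm(v)$ against $m(v_*)dv_*$, since $k>1+2s$. It has integral at most $C\omega(v_*)$ against $\omega(v)dv$, since $a>2s$. This gives \eqref{bar2}.
\end{proof}

\subsection{Entropy dissipation}
Let $\Pi$ denote the average over the circles $R=\mathrm{const}$, and let
$$D_N(f)=\frac14\iiint\beta_N(ff_*-f'f'_*)\log\frac{ff_*}{f'f'_*}\,d\theta dvdv_*.$$
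The first inequality below is the one underlying Villani's H-solutions \cite{V}.

\begin{lemma}\label{entropy}
Let $f\ge0$ have finite mass and energy, let $F=\sqrt{ff_*}$, and let $\chi$ be Lipschitz. For $N<\infty$,
\begin{gather}
\Big|\int K_N(f,f)\chi\,dv\Big|^2\le CD_N(f)\iiint\beta ff_*|\chi(v')-\chi(v)|^2,\label{e1}\\
\|F^2-\Pi(F^2)\|_{L^1(\R^2)}\le C\rho\,D_N(f)^{1/2},\label{e2}\\
\iint_{R\le R_1}ff_*R^2\le4\iint_{R\le R_1}ff_*|v-v_*|^2+CD_N(f).\label{e3}
\end{gather}
\end{lemma}

\begin{proof}
We have $D_N\ge\iiint\beta_N(F'-F)^2$ and $\int K_N(f,f)\chi=\frac12\iiint\beta_N(F^2-F'^2)(\chi(v')-\chi(v))$. The Cauchy--Schwarz inequality gives \eqref{e1}. Expanding $F$ in Fourier series on each circle gives $\|F-\Pi F\|_{L^2}^2\le CD_N$. This implies \eqref{e2}. It also implies \eqref{e3}, because $\Pi(|v-v_*|^2)=R^2$.
\end{proof}

\subsection{A weighted bilinear estimate}
Write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and scalar product of $L^2(\R_v)$. Let $W=\jp v^{a+1/2}$, and let $X$ be the space with norm $\|u\|_X=\|Wu\|$. Then $m\in X$, and $\int|u|\jp v^{\max(1,2s)}dv\le C\|u\|_X$. Put
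$$\mathcal A\phi=L\phi(\cdot,0)=\int\beta\big(\phi(v\cos\theta)-\phi(v)\big)d\theta,\qquad\|\phi\|_+^2=\|\jp{D_v}^{2s}\phi\|^2+\|\mathcal A\phi\|^2.$$
We also use the Hilbertian dual norm $\|F\|_-=\sup_{\phi\in\mathscr S}|(WF,\phi)|/\|\phi\|_+$.

\begin{lemma}\label{bilinear}
For $g,u\in X$ and $\phi\in\mathscr S(\R)$,
\begin{gather}
\|L\phi(\cdot,v_*)-\mathcal A\phi\|\le C|v_*|^{2s}\||D_v|^{2s}\phi\|,\label{b1}\\
\big|\big(WK(g,u)-K(g,Wu),\phi\big)\big|\le C\|g\|_X\|u\|_X\|\phi\|_{H^s},\label{b2}\\
\|K(g,u)\|_-\le C\|g\|_X\|u\|_X,\qquad\|K(g,\mu)\|_X\le C\|g\|_X.\label{b3}
\end{gather}
\end{lemma}

\begin{proof}
The Fourier transform of $L\phi(\cdot,v_*)$ is
\begin{equation}\label{FT}
\int\beta\Big[\frac{\cos(v_*\eta\tan\theta)}{\cos\theta}\hat\phi\Big(\frac\eta{\cos\theta}\Big)-\hat\phi(\eta)\Big]d\theta.
\end{equation}
Since $\int\beta\min(1,v_*^2\eta^2\theta^2)d\theta\le C|v_*\eta|^{2s}$, the Cauchy--Schwarz inequality in $\theta$ and the change of variable $\eta\mapsto\eta/\cos\theta$ give \eqref{b1}.

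The quantity in \eqref{b2} is $\iiint\beta g_*u\,(W(v')-W(v))\,\overline{\phi(v')}$. Where $|v_*\theta|>\jp v/4$, we have $W(v)+W(v')\le C|v_*\theta|^{a+1/2}$. Integrating first in $v_*$, we bound this part by $C\|g\|_X\|u\|_{L^1}\|\phi\|\int\beta|\theta|^ad\theta$.

Where $|v_*\theta|\le\jp v/4$, we write $\phi(v')=\phi(v)+(\phi(v')-\phi(v))$. By Taylor's formula, the integral of $\beta(W(v')-W(v))$ over these angles is $O(W(v)\jp{v_*}^{2s})$. This takes care of the first term. For the second, we use
$$|W(v')-W(v)|\le CW(v)\Big(\theta^2+\min\Big(1,\frac{|v_*\theta|}{\jp v}\Big)\Big),\qquad\Big\|\frac{\phi(v')-\phi(v)}{\jp v}\Big\|\le C\big(|\theta|\jp{v_*}\big)^s\|\phi\|_{H^s}.$$
The last bound follows by interpolation between $L^2$ and $H^1$. The resulting angular integral is
$$\int\beta\big[\theta^2+\min(1,|\theta|\jp{v_*})^{1+s}\big]d\theta\le C\jp{v_*}^{2s},$$
and \eqref{b2} follows.

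The first bound in \eqref{b3} follows from \eqref{b1} and \eqref{b2}. The second follows from \eqref{bar1} and Hardy's inequality, since $a>2s$.
\end{proof}

\section{Hypoelliptic estimate for the linearized Kac operator}\label{s3}

Our solutions have only two moments, so we need an estimate which loses no weight. For $(\tau,\xi)\in\R^2$, the variables dual to $(t,x)$, set
$$M=1+|\tau|^{\frac s{1+s}}+|\xi|^{\frac{2s}{1+2s}},\qquad P=i(\tau+\xi v)+1+c_\beta-K(\mu,\cdot),\qquad c_\beta=\int\beta\Big(\frac1{\cos\theta}-1\Big)d\theta.$$
The next proof uses a multiplier in the spirit of \cite{HP,LMPX}.

\begin{lemma}\label{apriori}
For all $\phi\in\mathscr S(\R)$, we have $\|\phi\|_++M\|\phi\|\le C(\|P^*\phi\|+\|\phi\|)$. Moreover, $P^*\mathscr S(\R)$ is dense in $L^2(\R)$.
\end{lemma}

\begin{proof}
\emph{The multiplier.} Let $0<\alpha<2$ and $c>0$. For $B$ large, $q_0(y)=\jp y^\alpha+B(2-\arctan y)$ satisfies $c|y|^\alpha q_0-\frac12q_0'\ge c'\jp y^{2\alpha}$. With $\Xi=|\xi|^{1/(1+\alpha)}$, put $q(\eta)=\Xi^\alpha q_0(\eta\operatorname{sgn}\xi/\Xi)$, and $q=|\eta|^\alpha$ if $\xi=0$. Then
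\begin{equation}\label{mult}
q\approx(|\eta|+\Xi)^\alpha,\qquad|\eta q'|\le Cq,\qquad c|\eta|^\alpha q-\tfrac12\xi q'\ge c''q^2.
\end{equation}
On the Fourier side, the real part of the scalar product of $-i(\tau+\xi v)\phi$ with $q(D_v)\phi$ is $-\frac\xi2\int q'|\hat\phi|^2d\eta$.

\emph{The diffusive part.} Take $\alpha=2s$ and $F=\sqrt q|\hat\phi|$. By \eqref{FT}, the real part of the contribution of $K(\mu,\cdot)^*$ is at most
\begin{align*}
&\iint\beta\Big[(1+C\theta^2)\hat\mu(\eta\tan\theta)F(\eta)F\Big(\frac\eta{\cos\theta}\Big)-F(\eta)^2\Big]d\eta d\theta\\
&\qquad\le\iint\beta\big[\hat\mu(\eta\sin\theta)-1+C\theta^2\big]F(\eta)^2d\eta d\theta\le\int\big(C-c|\eta|^{2s}\big)F^2d\eta,
\end{align*}
where $c$ does not depend on $q$. Hence \eqref{mult} gives
$$\||D_v|^{2s}\phi\|+|\xi|^{\frac{2s}{1+2s}}\|\phi\|\le C(\|P^*\phi\|+\|\phi\|).$$
By \eqref{b1}, the function $h=-i(\tau+\xi v)\phi-\mathcal A\phi$ obeys the same bound in $L^2$.

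\emph{The dilation part.} The operator $\mathcal A$ acts separately on the two half-lines, and we consider $v>0$. Take a partition $\sum_j\chi_j^2=1$ with $\chi_j(v)=\chi(\delta^{-1}\log v-j)$ and $\chi\in C_c^\infty(-1,1)$. Since $\sum_j|\chi_j(v)-\chi_j(v\cos\theta)|^2\le C_\delta\theta^4$, we have
\begin{equation}\label{comm}
\sum_j\|[\mathcal A,\chi_j]\phi\|^2\le C_\delta\|\phi\|^2.
\end{equation}
Let $\phi_j=\chi_j\phi$ and $V=e^{j\delta}$. We use the variable $y=v(1-\cos\theta)$ and \eqref{beta}. Up to an operator bounded on $L^2$, $-\mathcal A\phi_j$ is a positive multiple of
$$v^s\int_0^{(1-2^{-1/2})v}\frac{\phi_j(v)-\phi_j(v-y)}{y^{1+s}}\,dy.$$
Let $\partial^s$ be the multiplier $(i\eta)^s$. Up to a constant, it is given by the same integral over $(0,\infty)$, without the factor $v^s$. On $[Ve^{-2\delta},Ve^{2\delta}]$ we have $v^s=V^s(1+O(\delta))$. Outside this interval, only the values $y\ge c\delta V$ contribute. Thus, for some $c_1>0$,
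$$\|\mathcal A\phi_j+c_1V^s\partial^s\phi_j\|\le C\delta V^s\|\partial^s\phi_j\|+C_\delta\|\phi_j\|.$$
Put $P_V=-i(\tau+\xi v)+c_1V^s\partial^s$. Since $\operatorname{Re}(i\eta)^s=\cos(\frac{\pi s}2)|\eta|^s$, we may apply \eqref{mult} with $\alpha=s$ and with $\xi V^{-s}$ in place of $\xi$. This gives
$$V^s\|\partial^s\phi_j\|+|V\xi|^{\frac s{1+s}}\|\phi_j\|+\|(\tau+\xi v)\phi_j\|\le C\|P_V\phi_j\|.$$
Either $|\tau|\le4|V\xi|$, or $|\tau+\xi v|\ge|\tau|/2$ on the support of $\phi_j$. Fixing $\delta$ small, we conclude that
$$\|\mathcal A\phi_j\|+|\tau|^{\frac s{1+s}}\|\phi_j\|\le C\big(\|\chi_jh\|+\|[\mathcal A,\chi_j]\phi\|+\|\phi_j\|\big).$$
Summing the squares and using \eqref{comm} proves the estimate.

\emph{Density.} Let $u\in L^2$ satisfy $Pu=0$, and let $u_n=\psi(D_v/n)u$, where $\psi\ge0$ is a cutoff equal to $1$ near $0$. By \eqref{FT},
$$\|Pu_n\|\le C|\xi|n^{-1}\|u\|+C\|\one_{|\eta|\ge cn}\hat u\|\longrightarrow0.$$
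Since $u_n$ is smooth, we have the pointwise inequality $2\operatorname{Re}\bar u_nK(\mu,u_n)\le K(\mu,|u_n|^2)+c_\beta|u_n|^2$. We integrate it against $\psi(v/n')$ and let $n'\to\infty$, which gives $\|u_n\|\le\|Pu_n\|$. Hence $u=0$.
\end{proof}

\begin{proposition}\label{hypo}
If $u\in X$ satisfies $i(\tau+\xi v)u-K(\mu,u)-K(u,\mu)=F_1+F_0$, then
$$\|u\|_X\le C\|F_1\|_-+CM^{-1}\big(\|F_0\|_X+\|u\|_X\big).$$
\end{proposition}

\begin{proof}
We may assume that $M$ is large. Lemma~\ref{apriori} and interpolation then give
$$\|\phi\|_++M^{1/2}\|\phi\|_{H^s}+M\|\phi\|\le C\|P^*\phi\|.$$
By \eqref{b2} and \eqref{b3},
$$|(Wu,P^*\phi)|\le C\big(\|F_1\|_-+M^{-1}\|F_0\|_X+M^{-1/2}\|u\|_X\big)\|P^*\phi\|.$$
We conclude by density, absorbing the last term.
\end{proof}

\section{Global existence of weak solutions}\label{s4}

\subsection{A priori estimates for approximate solutions}
For $N<\infty$ and $f_0$ satisfying \eqref{data}, let $f=f^N$ solve
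\begin{equation}\label{app}
Yf=\kappa K_N(f,f),\qquad\kappa=(1+\rho/N)^{-1},\qquad f|_{t=0}=f_0.
\end{equation}
We call $f^N$ an \emph{approximate solution}. As recalled in Section~\ref{s71}, it conserves mass and energy, and
\begin{equation}\label{H}
\iint f^N\log f^N(t)\,dxdv+\mathcal D_N(t)\le\iint f_0\log f_0\,dxdv,\qquad\mathcal D_N(t)=\int_0^t\!\!\int\kappa D_N(f^N)\,dxdt'.
\end{equation}
Hence $\mathcal D_N(\infty)\le C$, and the functions $\omega f^N(t)$ lie in a fixed weakly compact subset of $L^1(\T\times\R)$.

Let $h=h(v)$ and $p=(\pm f-h)_+$. We have $\pm f-h\le p$, with equality where $p>0$. Therefore
\begin{equation}\label{kato}
Yp\le\kappa\one_{p>0}\big[K_N(f,p)+K_N(f,h)\big],\qquad\one_{p>0}K_N(f,p)=K_N(f,p)-\one_{p=0}K_N^+(f,p),
\end{equation}
where $K_N^+\ge0$ is the gain term. From now on, $J$ denotes a time interval of length at most $2$.

\begin{lemma}\label{count}
Approximate solutions satisfy $\int_J\int\kappa\iint ff_*\varpi\le C$.
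\end{lemma}

\begin{proof}
Call $\mathcal X$ the left side, which is finite since $\kappa\rho\le N$. Let $\phi(v)=v\jp v^{a-2}$ and $\Phi=\phi(v)-\phi(v_*)$. Then
$$c|v-v_*|^2\jp R^{a-2}\le(v-v_*)\Phi\le C\jp R^a.$$
Moreover, $|\phi(v')-\phi(v)|^2\le C\min(|\theta R|^2,|\theta R|^a)$, whose integral against $\beta$ is at most $C\varpi$. We apply the interaction identity \eqref{bony} with $p=q=f$ and $\ell=1$. Using $\int Yf\,dv=0$ and \eqref{e1}, we find
$$\mathcal C:=\int_J\!\int\!\!\iint ff_*|v-v_*|^2\jp R^{a-2}\le C+C\mathcal X^{1/2}.$$
On the other hand, $\mathcal X\le C(1+\mathcal C)$. For $R\le R_1$ this follows from \eqref{e3}. For $R\ge R_1$ it follows by testing \eqref{app} against $\omega$ and using Lemma~\ref{weights}(ii). The two inequalities bound $\mathcal X$.
\end{proof}

\subsection{Passage to the limit}

\begin{proposition}\label{limit}
Let $f_j$ be time translates of approximate solutions, defined on $J$, with data satisfying \eqref{data} and $N_j\to\infty$. A subsequence converges weakly in $L^1$, at each time, to a weak solution $f$. Moreover, for almost every $(t,x)$,
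\begin{equation}\label{ae}
\int f_j\chi\,dv\to\int f\chi\,dv\qquad\text{for every continuous }\chi=O(\omega).
\end{equation}
\end{proposition}

\begin{proof}
We often omit the index $j$. Put $p=(f-\lambda m)_+$ and $h=f-p$. Then $\sup_{t,j}\|\omega p\|_{L^1}\to0$ as $\lambda\to\infty$.

\emph{Step 1: velocity averages.} By \eqref{kato}, the function
$$Yh-\kappa K_N(f,h)+\lambda\kappa|K_N(f,m)|$$
is nonnegative. Its integral is bounded for fixed $\lambda$, by Lemma~\ref{barrier}. By Lemma~\ref{weights}(i), $K_N(f,h)$ is locally a sum of $v$-derivatives, of order at most two, of bounded measures. The averaging lemma of Section~\ref{s73} thus applies to $h$. Letting $\lambda\to\infty$ and extracting a subsequence, we obtain \eqref{ae}. In particular, $\kappa_j\to1$ almost everywhere.

\emph{Step 2: uniform integrability.} We claim that, for $0<w<1$, the functions $\kappa\iint_{w\le R\le1/w}ff_*$ are uniformly integrable on $J\times\T$. For $B>1$ we have the classical inequality
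$$ff_*\le Bf'f'_*+\frac1{\log B}(ff_*-f'f'_*)\log\frac{ff_*}{f'f'_*}.$$
We average it over $\theta\in[\frac\pi8,\frac\pi4]$. This reduces the pairs within an angle $\frac\pi{16}$ of the diagonal to the remaining ones, for which $|v-v_*|\ge cw$. By symmetry we may also assume $|v|\ge w/2$. The contribution of $hf_*$ is at most $C\lambda\rho$, which is uniformly integrable. It is therefore enough to prove that
\begin{equation}\label{ui}
\lim_{\lambda\to\infty}\sup_j\int_J\!\int\!\!\iint pf_*\,\chi_1(v)\chi_2(v_*)(v-v_*)^2=0
\end{equation}
for nonnegative $\chi_1\in C_c^\infty(\R\setminus\{0\})$ and $\chi_2\in C_c^\infty(\R)$.

Let $0\le\chi\in C_c^\infty(\R\setminus\{0\})$. Since $\lambda m\le f$ where $p>0$, inequality \eqref{kato} and Lemmas~\ref{weights} and~\ref{barrier} give
$$\int Yp\,\chi\,dv\le C_\chi\kappa\iint ff_*\varpi.$$
The integral of the left side over $J\times\T$ is bounded below. By Lemma~\ref{count}, $\int Yp\,\chi\,dv$ is thus bounded in $L^1(J\times\T)$, uniformly in $\lambda$ and $j$. By linearity, the sign condition on $\chi$ can be dropped. Also, $\int Yf\,\chi\,dv$ is bounded in $L^1(J\times\T)$ for every $\chi\in C_c^\infty(\R)$, by \eqref{e1}.

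We now apply \eqref{bony} with $q=f$ and $\Phi=\chi_1(v)\chi_2(v_*)(v-v_*)$. It bounds the integral in \eqref{ui} by
$$\frac C\ell\sup_t\|p\|_{L^1}+C\sup_{t,x}\int_{|y-x|<\ell}\rho(t,y)\,dy.$$
Choosing $\ell$ small and then $\lambda$ large proves \eqref{ui}.

\emph{Step 3: the equation.} Let $\chi\in C_c^\infty(\R)$ be constant near $0$. Then $L_N\chi$ vanishes for small $R$, is $O(\jp R^{a'})$ for some $a'<a$, and converges locally uniformly to $L\chi$. By Step~2 and Lemma~\ref{count}, $\kappa_j\int K_{N_j}(f_j,f_j)\chi$ is uniformly integrable. By \eqref{ae} it converges almost everywhere, hence in $L^1$, to $\int K(f,f)\chi$. This gives the weak equation for such $\chi$, as well as weak equicontinuity in time.

For a general $\chi$, let $r_w=(\chi-\chi(0))\psi(v/w)$, where $\psi$ is a cutoff equal to $1$ near $0$. Then $\chi-r_w$ is constant near $0$, and $|r_w|\le Cw$. Passing to the pointwise limit in \eqref{e1}, we get
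$$\Big|\int K(f,f)r_w\,dv\Big|^2\le C\liminf_j\kappa_jD_{N_j}(f_j)\,\iint ff_*\min(R^2,w^{2-2s}R^{2s}).$$
By Fatou's lemma, the lower limit and $\iint ff_*\varpi$ are integrable on $J\times\T$. Hence $\int K(f,f)r_w\,dv\to0$ in $L^1$ as $w\to0$, and the equation holds for $\chi$.
\end{proof}

\begin{lemma}\label{near}
For every $\eps>0$ there is $\delta>0$ with the following property. If $N\ge1/\delta$, $t_0\ge0$ and $\mathcal D_N(t_0+2)-\mathcal D_N(t_0)\le\delta$, then some $\mu\in\mathscr M$ satisfies
$$\int_{t_0}^{t_0+2}\!\!\iint|f^N-\mu|\,\omega\le\eps.$$
\end{lemma}

\begin{proof}
Otherwise we take a sequence of counterexamples with $\delta\to0$, translate it to $J=[0,2]$ and apply Proposition~\ref{limit}. We may assume $D_{N_j}(f_j)\to0$ almost everywhere. Fix a point $(t,x)$ where this and \eqref{ae} hold.

By \eqref{e2}, the function $ff_*$ is radial. Thus $\hat f(\eta)\hat f(\eta_*)=\hat f(0)\hat f(\sqrt{\eta^2+\eta_*^2})$, and $f(t,x,\cdot)$ is zero or a centered Gaussian. Integrating in $v_*$, we also deduce from \eqref{e2} that
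$$\rho_jf_j-\iint f_jf_{j*}\,\mathfrak a_R\longrightarrow0\quad\text{in }L^1(\R),$$
where $\mathfrak a_R$ is the arcsine density on $(-R,R)$. The map $R\mapsto\mathfrak a_R$ is bounded and continuous from $(0,\infty)$ to $L^1$. So $f_j(t,x,\cdot)$ converges strongly in $L^1$. By Vitali's theorem, $\omega f_j\to\omega f$ in $L^1(J\times\T\times\R)$.

Finally, $Yf=K(f,f)=0$ and $f$ is even in $v$, so $\partial_tf=\partial_xf=0$. Hence $f\in\mathscr M$, which is a contradiction.
\end{proof}

\section{Pointwise bounds by a De Giorgi iteration in $L^1$}\label{s5}

Fix $\lambda_*\in(0,1)$ such that $\mu-\lambda_*m\ge c>0$ on $[1,2]$ for all $\mu\in\mathscr M$. The purpose of this section is to prove the following statement.

\begin{proposition}\label{DG}
For every $0<\bar\lambda\le\lambda_*$ there is $\eps>0$ with the following property. Let $f_j\to f$ be as in Proposition~\ref{limit}, with $J=[0,2]$, and let $\mu\in\mathscr M$. If
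$$\limsup_j\int_0^2\!\!\iint|f_j-\mu|\,\omega\le\eps,$$
then $|f-\mu|\le\bar\lambda m$ almost everywhere on $[\bar\lambda/2,2]\times\T\times\R$.
\end{proposition}

In the two lemmas below, $f$ is a translate of an approximate solution. For $0\le\lambda\le\lambda_*$ and $0<w\le1$, define
$$p_\lambda=(|f-\mu|-\lambda m)_+,\qquad\mathfrak d_\lambda(t,x)=\kappa\iiint\beta_Nf_*\,p_\lambda\,\omega(v')\one_{p_\lambda(v')=0},$$
$$\mathcal C_\lambda(w;J)=\int_J\!\int\!\!\iint_{R\ge5w}p_\lambda p_{\lambda*}\,\omega\omega_*\,|v-v_*|^2\jp R^{\iota-2}.$$
The quantity $\mathfrak d_\lambda$ is the rate at which collisions remove the excess, and $\mathcal C_\lambda$ counts the crossings between excess particles.

\subsection{Energy and interaction estimates for the excess}

\begin{lemma}\label{energy}
There is $\eps_1>0$ with the following property. Let $0<d\le\lambda\le\lambda_*$, $0\le t_0\le1$ and $A=\int_{t_0}^2\iint p_{\lambda-d}\,\omega$. If $A/d\le\eps_1$, then, with $J=[t_0+d,2]$ and for all $0<w\le1$,
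$$\int_J\!\int\mathfrak d_\lambda\le C\frac Ad,\qquad\mathcal C_\lambda(w;J)\le Cw^{-6}\Big(\frac Ad\Big)^{3/2}.$$
\end{lemma}

\begin{proof}
Write $p=p_\lambda$ and $\mathfrak s(t,x)=d^{-1}\int p_{\lambda-d}\,\omega\,dv$. The function $p$ is the sum of the two functions $(\pm f-(\pm\mu+\lambda m))_+$, which have disjoint supports. So \eqref{kato} gives
$$Yp\le\kappa\Big[K_N(f,p)-\one_{p=0}K_N^+(f,p)+\one_{p>0}\big(|K_N(f,\mu)|+|K_N(f,m)|\big)\Big].$$
We have $|f-p|\le Cm$ and $p+dm\one_{p>0}\le p_{\lambda-d}$. Let $\chi\ge0$ satisfy $|\chi^{(j)}|\le B\jp v^{a-j}$ for $j\le2$. Lemma~\ref{weights}(i) and \eqref{bar2} give
\begin{equation}\label{sub}
\int Yp\,\chi\,dv\le\frac\kappa2\iint pp_*\Delta_N\chi+CB\mathfrak s.
\end{equation}
When $\chi=\omega$, the term $\mathfrak d_\lambda$ may be added to the left side.

For an interval $J'\subset[t_0,2]$, write $\mathcal C(w)=\mathcal C_\lambda(w;J')$ and
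$$U=\sup_{J'}\iint p\,\omega+\int_{J'}\!\int\mathfrak s,\qquad\mathcal X(w)=\int_{J'}\!\int\kappa\iint_{R\ge w}pp_*\jp R^a.$$
In the first three steps we assume $U\le1$.

\emph{Step 1: crossing particles.} Let $\varphi$ be smooth, odd and nondecreasing, with $\varphi=0$ on $[-1,1]$ and $\varphi(v)=v$ for $|v|\ge2$. Put $\varphi_w(v)=w\varphi(v/w)$ and
$$\Theta(v,v_*)=\frac{\varphi_w(v)-\varphi_w(v_*)}{(1+\varphi_w(v)^2+\varphi_w(v_*)^2)^{1-\iota/2}}.$$
Then $|\Theta|\le\sqrt2$. Since $R\ge5w$ implies $\max(|v|,|v_*|)\ge3w$, we have
$$c|v-v_*|^2\jp R^{\iota-2}\one_{R\ge5w}\le(v-v_*)\Theta\le C\jp R^\iota.$$
We apply \eqref{bony} with $q=p$, $\ell=1$ and $\Phi=\omega\omega_*\Theta$. To its right side we add and subtract the increment of $(\iint p\omega)^2$ over $J'$. The boundary terms are $O(U^2)$. The term averaged in $(x,y)$ is at most
$$C\sup_{J'}\Big(\iint p\,\omega\Big)\Big(\iint p\,\omega\jp v^\iota\Big)\le CU^{3/2},$$
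because $a+2\iota=2$ and the energy is bounded. The remaining terms add up to
$$2\int_{J'}\iint p(t,y,u)\omega(u)\iint Yp(t,x,v)\chi(v)\,dvdx\,dudy\,dt,\qquad\chi(v)=\omega(v)\big(1-S_1(x-y)\Theta(v,u)\big).$$
The function $\chi$ is positive, so \eqref{sub} applies, with $B=C/w$. It is a multiple of $1+v^2$ on $[-w,w]$, so $\Delta_N\chi=0$ for $R\le w$. We obtain
\begin{equation}\label{B1}
\mathcal C(w)\le Cw^{-1}U\big(U^{1/2}+\mathcal X(w)\big).
\end{equation}

\emph{Step 2: particles with nearly equal velocities.} We use \eqref{sub} with $\chi=\omega(\cdot/w)$ and $B=Cw^{-2}$. By scaling, Lemma~\ref{weights}(ii) gives
$$\Delta_N\chi\le-c\jp R^a\one_{R\ge R_1w}+Cw^{-2}|v-v_*|^2\jp R^{a-2}\one_{R\ge5w}.$$
Since $\jp R^a\le C\omega\omega_*$, it follows that
\begin{equation}\label{B2}
\mathcal X(R_1w)\le Cw^{-2}\big(U+\mathcal C(w)\big).
\end{equation}

\emph{Step 3: superlinearity.} Since $p\le f+\mu$, Lemma~\ref{count} gives $\mathcal X(w)\le Cw^{-2}$ for all $w\le1$. Then \eqref{B1} gives $\mathcal C(w/R_1)\le Cw^{-3}U$, and \eqref{B2} gives $\mathcal X(w)\le Cw^{-5}U$. A second use of \eqref{B1} yields
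\begin{equation}\label{B3}
\mathcal C(w)\le Cw^{-6}U^{3/2}.
\end{equation}

\emph{Step 4: conclusion.} Choose $\bar t\in[t_0,t_0+d]$ such that $\iint p(\bar t)\omega\le A/d$, and take $J'=[\bar t,t]$. We use \eqref{sub} with $\chi=\omega$, Lemma~\ref{weights}(ii), and \eqref{B3} with $w=1$. As long as $U\le1$, they give
$$U+\int_{J'}\!\int\mathfrak d_\lambda\le C\frac Ad+CU^{3/2}.$$
The quantity $U$ is continuous in $t$ and is at most $A/d$ at $t=\bar t$. If $\eps_1$ is small, it follows that $U\le2CA/d$ up to $t=2$. Both estimates follow.
\end{proof}

\subsection{Thin and thick level sets}

\begin{lemma}\label{thin}
There is $w_0>0$ such that, for $0<w\le w_0$, $N\ge w^{-1/2}$ and $0<d\le\lambda\le\lambda_*$,
$$\int_J\!\iint\kappa p_\lambda\omega\le Cw^s\int_J\!\int\mathfrak d_\lambda+\frac1{dw^3}\,\mathcal C_{\lambda-d}(w;J).$$
\end{lemma}

\begin{proof}
Fix $(t,x)$, let $E=\{v:p_\lambda>0\}$, and put
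$$I(v)=\int_E\one_{R\ge5w}|v-v_*|^2\jp R^{\iota-2}m(v_*)\omega(v_*)\,dv_*.$$
Since $m\one_E\le p_{\lambda-d}/d$, the velocities with $I(v)\ge w^3$ contribute at most the last term.

Suppose that $I(v)<w^3$. If $|v_*|\le3\jp v$ and $|v-v_*|\ge10w\jp v$, the integrand of $I(v)$ is at least $cw^2\jp{v_*}^{-1}$. Therefore
$$\big|E\cap[-3\jp v,3\jp v]\big|\le Cw\jp v,\qquad\big|E\cap[1,2]\big|\le Cw.$$
For the second bound we used that, for small $w$, the excluded interval meets $[1,2]$ only if $\jp v\le C$. Thus $[1,2]\setminus E$ has measure at least $\frac12$, and $f\ge c$ on this set.

Let $v_*\in[1,2]\setminus E$ and $\theta_0=C_1\sqrt w\le\frac\pi8$, with $C_1\ge1$. Consider the angles with the sign of $v$ and with $\theta_0\le|\theta|\le2\theta_0$. For these,
$$|\partial_\theta v'|=v\sin\theta+v_*\cos\theta\ge c\theta_0\jp v,\qquad|v'|\le3\jp v,\qquad\omega(v')\ge c\,\omega(v).$$
The angles for which $v'\in E$ have measure at most $Cw/\theta_0$, which is less than $\theta_0/2$ if $C_1$ is large. Hence
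$$\iint\beta_Nf_*\,\omega(v')\one_{v'\notin E}\,d\theta dv_*\ge c\theta_0^{-2s}\omega(v)\ge c'w^{-s}\omega(v).$$
These velocities therefore contribute at most the first term.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{DG}]
Let $d_n=2^{-n-2}\bar\lambda$ and $\lambda_n=(1-2^{-n})\bar\lambda$, so that $\lambda_{n+1}=\lambda_n+2d_n$. Put
$$A_n=\limsup_j\int_{\lambda_n/2}^2\iint\big(|f_j-\mu|-\lambda_nm\big)_+\,\omega.$$
Suppose that $A_n<\eps_1d_n$. We apply Lemma~\ref{energy} at the levels $\lambda_n+d_n$ and $\lambda_{n+1}$, and Lemma~\ref{thin} at the level $\lambda_{n+1}$. By weak compactness, $(1-\kappa_j)(f_j+\mu)\omega\to0$ in $L^1$, so the factor $\kappa$ disappears in the limit. For every $w\le w_0$ we obtain
$$A_{n+1}\le Cw^sd_n^{-1}A_n+Cw^{-9}d_n^{-5/2}A_n^{3/2}.$$
If $0<A_n\le w_0^{20}$, the choice $w=A_n^{1/20}$ gives
$$A_{n+1}\le Cd_n^{-5/2}A_n^{1+s/20}.$$
For $\eps$ small, induction gives $A_n\le2^{-50n/s}\eps$, and the two smallness conditions hold at each step. Thus $A_n\to0$. The proposition follows by weak lower semicontinuity.
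\end{proof}

\section{Gevrey regularizing effect}\label{s6}

\subsection{Regularity of solutions uniformly close to a Maxwellian}

\begin{proposition}\label{smooth}
For every $0<t_1\le1$ there are $\lambda\in(0,\lambda_*]$ and $C$ with the following property. If $f$ is a weak solution on $(0,t_1)$ with $|f-\mu|\le\lambda m$ for some $\mu\in\mathscr M$, then \eqref{gev} holds for $\frac{t_1}2\le t\le\frac{3t_1}4$.
\end{proposition}

\begin{proof}
We take $t_1=1$; in general only the cutoffs change. Let $\nu=\frac{2s}{1+2s}$ and $g=f-\mu$. Then $\|g\|_{L^\infty_{t,x}X}\le C\lambda$ and
$$\mathcal Lg:=Yg-K(\mu,g)-K(g,\mu)=K(g,g).$$

\emph{Step 1: Sobolev regularity in $(t,x)$.} Let $\chi\in C_c^\infty(0,1)$ satisfy $0\le\chi\le1$ and $\chi=1$ on $[\frac1{10},\frac9{10}]$. Put $u_j=\chi^{2^j}g$ and $\gamma_j=2\partial_t(\chi^{2^j})$. Then
$$\mathcal Lu_{j+1}=K(u_j,u_j)+\gamma_ju_j.$$
Let $B=4^{(1+s)/s}$, and let $e_j$ be the norm in $L^2_{t,x}X$ of the part of $u_j$ with frequencies $|(\tau,\xi)|\ge B^j$. With a smooth multiplier, split $u_j=u^\flat+u^\sharp$. Here $u^\flat$ has frequencies at most $2B^j$, $\|u^\sharp\|_{L^2X}\le e_j$, and both parts are $O(\lambda)$ in $L^\infty X$.

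At frequencies above $B^{j+1}$, the term $K(u^\flat,u^\flat)$ vanishes and $M\ge c4^j$. Since $|\partial_t^n\gamma_j|\le C_n2^{j(n+1)}$ for all $n$, the part of $\gamma_ju^\flat$ at these frequencies is $O(\lambda B^{-6j})$. Proposition~\ref{hypo}, \eqref{b3} and Plancherel's theorem give, for large $j$,
$$e_{j+1}\le C(\lambda+2^{-j})e_j+C\lambda B^{-6j}.$$
For $\lambda$ small this implies $e_j\le C\lambda B^{-5j}$. If $\tilde\chi$ is a cutoff supported in $\{\chi=1\}$, then $\tilde\chi g=\tilde\chi u_j$ for every $j$. The same splitting then shows that
\begin{equation}\label{H4}
\|g\|_{H^4(I\times\T;X)}\le C\lambda,\qquad I=(\tfrac18,\tfrac78).
\end{equation}

\emph{Step 2: Gevrey regularity in $x$.} Choose $\varphi,\chi\in C_c^\infty(I)$ with values in $[0,1]$, such that $\varphi=1$ on $[\frac14,\frac34]$ and $\chi=1$ near the support of $\varphi$. Let $g_\xi$ be the Fourier coefficients of $g$ in $x$. For $n\ge1$ and $\delta\ge0$, put
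$$\mathcal E=e^{\delta\varphi(t)\min(\jp\xi,n)^\nu},\qquad\mathcal N=\sum_\xi\Big(\jp\xi\|\mathcal Eg_\xi\|_{L^2(I;X)}+\|\mathcal E\partial_tg_\xi\|_{L^2(I;X)}\Big).$$
The weight $\mathcal E$ is submultiplicative in $\xi$, and $\sum_\xi\|\mathcal Eg_\xi\|_{L^\infty(I;X)}\le C\mathcal N$. We apply Proposition~\ref{hypo} to $\chi\mathcal Eg_\xi$, using $M\ge\jp\xi^\nu$ and the fact that $\mathcal E=1$ where $\chi\ne1$. This gives
$$\|\mathcal Eg_\xi\|_{L^2X}\le C\big\|\,\|\mathcal EK(g,g)_\xi\|_-\big\|_{L^2}+C(\delta+\jp\xi^{-\nu})\|\mathcal Eg_\xi\|_{L^2X}+\|g_\xi\|_{L^2X}.$$
The analogous inequality holds for $\partial_tg$. If $\delta\le\delta_0$ with $\delta_0$ small, the middle term is absorbed for large $\xi$, and it is controlled by \eqref{H4} for bounded $\xi$. By \eqref{b3} we get $\mathcal N\le C\lambda+C\mathcal N^2$.

Now $\mathcal N$ is continuous in $\delta$ and is $O(\lambda)$ at $\delta=0$. For small $\lambda$ it thus remains $O(\lambda)$ up to $\delta_0$. Letting $n\to\infty$, we obtain
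\begin{equation}\label{gx}
\sup_{1/4\le t\le3/4}\sum_\xi e^{\delta_0\jp\xi^\nu}\|g_\xi(t)\|_X\le C.
\end{equation}

\emph{Step 3: Gevrey regularity in $v$.} We use the concavity of the Gevrey weight in $\eta^2$, as in \cite{BHRV}. Let $\hat f(t,x,\eta)$ be the Fourier transform in $v$. For $\frac14\le t\le\frac34$, put
$$G(t,\eta)=e^{\delta(t-1/4)\min(\jp\eta,n)^\nu},\qquad G_\eps=\jp{\eps\eta}^{-2}G.$$
Suppose that $\|G\hat f\|_{L^2_{x,\eta}}\le B_1$ on $[\frac14,t']$, where $B_1$ is chosen below. By \eqref{H4}, $\hat f$ is bounded and Lipschitz in $(x,\eta)$. Hence $G|\hat f|^2\le CB_1$ pointwise.

Let $\zeta=\eta\sin\theta$. Since $|\zeta|\le|\eta\cos\theta|$, concavity gives $\jp\eta^\nu-\jp{\eta\cos\theta}^\nu\le\frac\nu2\zeta^2\jp\zeta^{\nu-2}$. As $\frac\nu2<\frac13$, we get
$$r:=\frac{G_\eps(\eta)}{G_\eps(\eta\cos\theta)}\le\min\big(e^{\delta\zeta^2},G(\zeta)^{1/3}\big).$$
Thus $r|\hat f(\zeta)|\le CB_1^{1/3}(\hat\mu(\zeta)+\lambda)^{1/3}\le\rho/2$, provided that $|\zeta|$ is large and $\lambda$ is small, depending on $B_1$. Also, $|\hat f(\zeta)|\le\rho-c\min(1,\zeta^2)$, because $f\ge0$ and $f\ge c$ on $[1,2]$. For $\delta$ small we conclude that
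$$r|\hat f(\zeta)|\le\rho-c\min(1,\zeta^2)\qquad\text{for all }\zeta,$$
with $c$ independent of $B_1$.

We now use Bobylev's formula,
$$\widehat{K(f,f)}(\eta)=\int\beta\big[\hat f(\eta\sin\theta)\hat f(\eta\cos\theta)-\rho\hat f(\eta)\big]d\theta.$$
Since $f\le Cm$, the integral converges in $L^2$ after multiplication by $\jp\eta^{-2}$. With $F=G_\eps|\hat f|$, the collision operator contributes to $\frac12\frac d{dt}\|F\|^2_{L^2_{x,\eta}}$ at most
$$\iiint\beta\Big[\big(\rho-c\min(1,\zeta^2)\big)F(\eta)F(\eta\cos\theta)-\rho F(\eta)^2\Big]\le\iint\big(C-c|\eta|^{2s}\big)F^2.$$
In the variables $(\xi,\eta)$, the transport term is bounded by the quadratic form of the multiplier $C|\xi|\jp\eta^{-1}(\delta\jp\eta^\nu+1)G_\eps^2$. Where $|\xi|\le\jp\eta$, it is absorbed up to $C\|F\|^2_{L^2}$, since $\nu\le2s$. Where $|\xi|>\jp\eta$, it is bounded by \eqref{gx} if $\delta\le\delta_0/2$. Hence
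$$\frac d{dt}\|F\|_{L^2}^2\le C\|F\|_{L^2}^2+C,$$
with $C$ independent of $B_1$, $n$ and $\eps$. Letting $\eps\to0$, we get $\|G\hat f\|_{L^2}\le B_0$ on $[\frac14,t']$, with $B_0$ independent of $B_1$. We choose $B_1=2B_0$, and by continuity the bound holds up to $t=\frac34$. Letting $n\to\infty$ and recalling \eqref{gx}, we find
$$\|e^{c\jp{D_x}^\nu}f(t)\|_{L^2}+\|e^{c\jp{D_v}^\nu}f(t)\|_{L^2}\le C,\qquad\tfrac12\le t\le\tfrac34.$$
Since $1/\nu=1+\frac1{2s}$, Sobolev's embedding gives \eqref{gev}.
\end{proof}

\subsection{Proof of the main theorems}
By Proposition~\ref{limit} and Helly's theorem, there is a sequence $N\to\infty$ along which $f^N$ converges to a global weak solution $f$, and $\mathcal D_N$ converges pointwise to a bounded nondecreasing function $\mathcal D$. The mass is conserved. The energy and entropy bounds follow by lower semicontinuity.

Lemma~\ref{near}, the compactness of $\mathscr M$ and Proposition~\ref{DG} give, for each $0<\lambda\le\lambda_*$, a number $\delta(\lambda)>0$ such that
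\begin{equation}\label{key}
\mathcal D(t_0+2)-\mathcal D(t_0)<\delta(\lambda)\quad\Longrightarrow\quad\exists\mu\in\mathscr M,\quad|f-\mu|\le\lambda m\ \text{ on }[t_0+\tfrac\lambda2,t_0+2].
\end{equation}
Let $0<t_1\le1$, let $\lambda\le t_1$ be given by Proposition~\ref{smooth}, and put $\delta=\delta(\lambda)$. We apply that proposition on $(t-\frac{t_1}2,t+\frac{t_1}2)$. It shows that \eqref{gev} holds outside the set
$$\Sigma=[0,t_1)\cup\big\{t\ge t_1:\mathcal D(t+2)-\mathcal D(t-t_1)\ge\delta\big\}.$$
This set is bounded, because $\mathcal D$ has a finite limit. Its measure is at most $1+3\mathcal D(\infty)/\delta$. Taking $t_1=1$ proves Theorem~\ref{main}(i).

Under the assumption of Theorem~\ref{small}, with $\eps\le1$, condition \eqref{data} holds with an absolute constant $H_0$. By \eqref{H} and the conservation laws, $\mathcal D(\infty)\le\eps$. Hence $\Sigma=[0,t_1)$ if $\eps<\delta$, and Theorem~\ref{small} follows.

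It remains to prove Theorem~\ref{main}(ii). The construction of $f$ does not depend on $k$. So \eqref{key} shows that, for every $k<3$, there are $\mu_{\vartheta(t)}\in\mathscr M$ with $\|\jp v^k(f(t)-\mu_{\vartheta(t)})\|_{L^\infty}\to0$. The entropy of $\mu_\vartheta$ is strictly monotone in $\vartheta$. To see that $\vartheta(t)$ converges, it is therefore enough to check that $\iint f\log f$ is nonincreasing for large $t$.

For such $t$, the solution is classical and $f\le Cm$. For $\sigma>0$, let
$$Q=\frac{(f-\sigma)_+}\sigma,\qquad\psi=\log(1+Q),\qquad h=\min(f,\sigma)=fe^{-\psi}.$$
The inequality $y\le e^y-1$ gives
$$\int K_N(f,f)\psi\,dv\le\frac12\iiint\beta_Nhh_*\big[(1+Q')(1+Q'_*)-(1+Q)(1+Q_*)\big].$$
We have $h\le\sigma$, with equality where $Q>0$. So the terms which are quadratic in $Q$ have a nonpositive sum, and the linear ones are at most $c_\beta\rho\int h\,dv$. The function $\psi$ has compact support, and $K_N(f,f)\to K(f,f)$ locally uniformly. Thus
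$$\frac d{dt}\iint_{f>\sigma}\Big(f\log\frac f\sigma-f+\sigma\Big)\le C\int\min(m,\sigma)\,dv.$$
As $\sigma\to0$, the right side tends to $0$. The integral on the left equals $\iint f\log f-1-\log\sigma+o(1)$, because $f\le Cm$ and the mass is $1$. The entropy is therefore nonincreasing, and Theorem~\ref{main} is proved.\qed

\section{Appendix}\label{s7}

\subsection{The approximate equation}\label{s71}
The approximation \eqref{app} is that of \cite{DL}. The map $f\mapsto\kappa K_N(f,f)$ is globally Lipschitz on the positive cone of $L^1$. Its loss rate is bounded, and its gain term is bounded linearly in $L^1(\jp v^2dxdv)$ and in $L^\infty$. Hence \eqref{app} has a unique nonnegative solution. It is continuous in time with values in $L^1(\jp v^2dxdv)$, and it conserves mass and energy.

If $ce^{-v^2}\le f_0\le C$, then $|\log f|\le C_{N,t}\jp v^2$, and the usual computation gives \eqref{H}. The general case follows by approximating $f_0$ and using Fatou's lemma.

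\subsection{The interaction identity}\label{s72}
This identity goes back to \cite{Bo,C1}; the localized form is as in \cite{Z}. For $0<\ell\le1$, let $S_\ell$ be the odd function on $\T$ with $S_\ell'=\delta_0-\ell^{-1}\one_{|x|<\ell/2}$. It satisfies $|S_\ell|\le\frac12\one_{|x|\le\ell/2}$.

Let $p,q\ge0$ be continuous on $J$ with values in $L^1(\jp v^2dxdv)$, and let $Yp,Yq$ be integrable with the same weight. Let $\Phi(v,v_*)$ satisfy $(v-v_*)\Phi\ge0$ and $\jp{v-v_*}|\Phi|\le C\jp v^2\jp{v_*}^2$. Write
$$\mathcal B_S(p,q)=\iint S(x-y)\iint\Phi\,p(x,v)q(y,v_*)\,dvdv_*\,dxdy,\qquad T_\ell=\ell^{-1}\one_{|x|<\ell/2}.$$
Then
\begin{equation}\label{bony}
\int_J\!\int\!\!\iint(v-v_*)\Phi\,pq_*=\big[\mathcal B_{S_\ell}(p,q)\big]_{\partial J}+\int_J\Big(\mathcal B_{T_\ell}(vp,q)-\mathcal B_{T_\ell}(p,vq)-\mathcal B_{S_\ell}(Yp,q)-\mathcal B_{S_\ell}(p,Yq)\Big)dt,
\end{equation}
where the two terms in $T_\ell$ are read as a single integral with kernel $(v-v_*)\Phi$.

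For fixed $v\ne v_*$ and smooth functions of $(t,x)$, this is an integration by parts. It extends by density. Indeed, Duhamel's formula bounds $\|pq\|_{L^1_{t,x}}$ by a constant depending on $v-v_*$ times $(\|p\|_{L^\infty L^1}+\|Yp\|_{L^1})(\|q\|_{L^\infty L^1}+\|Yq\|_{L^1})$. One then integrates in $(v,v_*)$.

\subsection{Velocity averaging}\label{s73}
We use the following form of the averaging lemma \cite{DLM,BGP}. Let $h_j(t,x,v)$ be bounded in $L^\infty$, and let $Yh_j=\sum_{i\le2}\partial_v^i\mathfrak m_{ij}$, where the measures $\mathfrak m_{ij}$ are locally bounded uniformly in $j$. Then, for each $\chi\in C_c^\infty(\R)$, the sequence $\int h_j\chi\,dv$ is relatively compact in $L^1_{\mathrm{loc}}$.

\end{document}
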